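# Partial regularity and lower semicontinuity in nonlinear elasticity with determinant blow-up

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that minimizers of strongly quasiconvex elastic energies with $W(F)\to\infty$ as $\det F\to0$ are regular, and solve the equilibrium equations, outside a closed null set. No a priori bound on the gradient or the Jacobian is assumed. We also prove that $W^{1,p}$-quasiconvexity implies weak lower semicontinuity for such energies. In two dimensions we allow power and logarithmic barriers. In three dimensions we treat the displacement problem for limits of homeomorphisms, with logarithmic barriers. The main tool is a way of cutting off an orientation-preserving Sobolev map, at linear cost in energy, by lifting it through a branched covering.

## 1. Introduction

Maor and Mora [MM] showed that, under small traction loads, minimizers of finite elasticity converge after rescaling to minimizers of linear elasticity, in $W^{1,q}$ for $q<2$. This leaves open whether the strain is actually small anywhere, and whether the minimizers solve the equations being linearized. These are small-load cases of basic open problems of the nonlinear theory. For energies that blow up as $\det F\to0$, Ball [B2] asks whether minimizers are regular, have Jacobian bounded below, and satisfy the Euler–Lagrange equations. His Problem 1 asks for existence of minimizers under quasiconvexity. The common obstacle is that interpolating between two deformations destroys the condition $\det\nabla y>0$.

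**Previous results.** Partial regularity is due to Evans [E] and Acerbi–Fusco [AF2] for finite integrands of polynomial growth. The extensions in [FH, GK] and the recent results of [GT] also concern finite integrands. With determinant blow-up, the regularity results I know assume additional properties of the minimizer [BOP, Fo, Be], or concern small data for which the implicit function theorem applies [Z].

Existence is known for polyconvex energies [B1]. Beyond these, there is a relaxation theorem for energies whose quasiconvex envelope is polyconvex [CD]. In the plane, lower semicontinuity is known along uniformly bi-Lipschitz or uniformly quasiconformal sequences (see [BK]), and under the stronger condition of principal quasiconvexity [AFGKK].

### Hypotheses

Let $n\in\{2,3\}$, $p\ge n$ and $GL^+=\{\det F>0\}$. We assume throughout:

**(W1)** $W:\mathbb R^{n\times n}\to[0,\infty]$ is continuous and is finite exactly on $GL^+$. Moreover $W(F)\ge c|F|^p-C$, and $W(F)\to\infty$ as $\det F\to0^+$.

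**(W2)** For $F\in GL^+$ and $A,B$ near $I$,
$$|W(AFB)-W(F)|\le C(|A-I|+|B-I|)(1+W(F)).$$

**(W3)** *Only if $n=3$:* for some $a>0$ and all $A,F\in GL^+$ with $|A|\le1$,
$$|\log\det F|^a\le C(1+W(F)),\qquad W(AF)\le C(1+W(F)+|\log\det A|^a).$$

For $C^1$ energies, (W2) is the usual stress bound $|F^TDW|+|DW\,F^T|\le C(1+W)$ of [B2].

We call $W$ *quasiconvex* if it is $W^{1,p}$-quasiconvex in the sense of Ball–Murat [BM]. That is,
$$\int_{B_1}\big(W(A+\nabla\varphi)-W(A)\big)\ge\nu\int_{B_1}|\nabla\varphi|^2\qquad\text{for all }\varphi\in W^{1,p}_0(B_1;\mathbb R^n)\tag{1.1}$$
holds with $\nu=0$ for all $A\in GL^+$. It is *strongly quasiconvex* on an open set $\mathcal U\subset GL^+$ if (1.1) holds with $\nu>0$, locally uniformly in $A\in\mathcal U$.

The following standard energies satisfy these hypotheses and are strongly quasiconvex on $GL^+$:
$$|F|^p+(\det F)^{-s},\qquad |F|^p+(\det F)^2-\log\det F\qquad(n=2,\ p\ge2,\ s>0),$$
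$$|F|^p+|\operatorname{cof}F|^q+(\det F)^2-\log\det F\qquad(n=3,\ p\ge3,\ q\ge1).$$

A map $g:\mathbb R^n\to\mathbb R^n$ is *admissible* if $g\in W^{1,p}_{loc}$, $W(\nabla g)\in L^1_{loc}$, $g$ is proper, and its extension to $\mathbb S^n=\mathbb R^n\cup\{\infty\}$ is a uniform limit of homeomorphisms. Nothing is assumed about the energy of these homeomorphisms.

For a bounded open set $\Omega$ we consider two classes of deformations.

**(P)** $n=2$ and $p>2$. The class consists of all finite-energy maps in $W^{1,p}(\Omega;\mathbb R^2)$.

**(D)** $n\in\{2,3\}$ and $p\ge n$. The class consists of the admissible maps that agree outside $\Omega$ with a given orientation-preserving bi-Lipschitz homeomorphism $y_0$ of $\mathbb R^n$.

In (D) the topological condition expresses non-interpenetration. It is automatic when $n=2$ (see §2).

A *local minimizer with load $b$* minimizes $\int_\Omega W(\nabla y)-b\cdot y$ among the maps of the class that differ from it only on a compact subset of $\Omega$.

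### Results

**Theorem 1 (partial regularity).** *Let $W\in C^2(GL^+)$ be strongly quasiconvex on $GL^+$. Let $y$ be a local minimizer in (P) or (D), with load $b\in L^\infty$. Then there is an open set $\Omega_0\subset\Omega$ of full measure on which*
$$y\in C^{1,1/4}_{loc},\qquad\det\nabla y>0,\qquad\operatorname{div}DW(\nabla y)+b=0\ \text{ weakly}.$$
*If $W$ and $b$ are smooth, then $y\in C^\infty(\Omega_0)$.*

**Theorem 2 (semicontinuity and existence).** *Let $W$ be quasiconvex. Let $y_k$ belong to the class (P) or (D), have bounded energy, and converge weakly in $W^{1,p}(\Omega)$ to $y$. Then $y$ belongs to the same class and*
$$\int_\Omega W(\nabla y)\le\liminf_k\int_\Omega W(\nabla y_k).$$

By the direct method, minimizers therefore exist for the displacement problem (D), and for the planar mixed and equilibrated traction problems on Lipschitz domains with $p>2$. In (P), quasiconvexity is also necessary for semicontinuity [BM].

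The last result returns to the problem of [MM]. It needs no convexity assumption.

**Theorem 3 (pointwise linearization).** *Let $n=2$ and $p>2$. Let $W$ be frame indifferent, $C^3$ near $SO(2)$ and zero on $SO(2)$, with $W\ge c\operatorname{dist}^2(\cdot,SO(2))$. Let $\Omega$ be a Lipschitz domain, and let $f\in L^2(\partial\Omega)$ and $b\in L^\infty(\Omega)$ have zero resultant. Suppose $y_\varepsilon$ minimizes*
$$\int_\Omega W(\nabla y)-\varepsilon\int_{\partial\Omega}f\cdot y-\varepsilon\int_\Omega b\cdot y.$$
*Let $u_\varepsilon=\varepsilon^{-1}R_\varepsilon^T(y_\varepsilon-R_\varepsilon x-c_\varepsilon)$ be the rescaled displacement of [MM]. Then for each $\Omega'\Subset\Omega$ and all small $\varepsilon$, the map $y_\varepsilon$ solves the Euler–Lagrange equations in $\Omega'$, and $\|u_\varepsilon\|_{C^{1,1/4}(\Omega')}\le C$. In particular, the subsequential convergence to linear elasticity in [MM] holds in $C^1_{loc}(\Omega)$.*

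I do not prove everywhere or boundary regularity. In three dimensions, power barriers and traction conditions are not covered. I also do not show that smooth test functions suffice in (1.1).

**Method.** To make a map equal to the identity on a surface, we fold a thin layer onto itself, more and more finely towards the surface. On each piece where the folding reverses orientation, we replace the image cell by its complement in $\mathbb S^n$. This gives a branched covering, and we lift the map through it. The lift consists of small copies of the original map, so its energy is controlled linearly. In three dimensions we first collapse a null set so that the branch lines are respected.

The construction draws on Alexander's branched coverings [Al], on Sullivan's version of Kirby's lifting trick [Su], and on the Federer–Fleming deformation. We also use Lipschitz truncation [AF1] and the blow-up methods of [E, FM].

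## 2. Preliminaries

Put $V=1+W$ and $\omega(x)=(1+|x|)^{-2n}$. Call $g$ *$L$-tame* if $L^{-1}|x|\le|g(x)|\le L|x|$ for $|x|\ge2$.

A matrix in $GL^+$ which, together with its inverse, has norm at most $\lambda\ge2$ is a product of $O(\log\lambda)$ matrices near $I$. So (W2) gives an exponent $q_0$ such that
$$V(AFB)\le C\lambda^{q_0}V(F)\qquad\text{if }A,B\in GL^+,\ \ |A^{\pm1}|,|B^{\pm1}|\le\lambda.\tag{2.1}$$

We use the following standard facts.

**(F1)** [FG] A map in $W^{1,n}_{loc}$ with positive Jacobian a.e. is continuous and a.e. differentiable. Images and preimages of null sets are null. The area formula holds, and the degree at a.e. point equals the number of preimages. Families of such maps that are bounded in $W^{1,n}$ are locally equicontinuous.

**(F2)** [Y, Ar, Si, L] A continuous surjection of $\mathbb S^2$ is a uniform limit of homeomorphisms if and only if its fibres are connected. For $\mathbb S^3$ the condition is that the fibres be *cell-like*, that is, contractible within each of their neighbourhoods.

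Thus admissible maps have connected fibres and are a.e. injective. In the plane, every proper map of degree one with locally finite energy is admissible. Indeed, each component of the preimage of an open disc has degree at least one, so there is only one component, and the fibres are connected.

Degree theory and connectedness of fibres show that, for admissible $g$,
$$|g-\mathrm{id}|\le\eta\text{ on }\overline B_R\quad\Longrightarrow\quad g^{-1}(B_{R-\eta})\subset B_R.\tag{2.2}$$

**Lemma 4.** *If all but countably many fibres of a continuous surjection $f:\mathbb S^3\to\mathbb S^3$ are cell-like, then all are.*

*Proof.* Every point is the centre of arbitrarily small closed balls $B$ whose boundaries avoid the exceptional values. A decreasing intersection of cell-like sets is cell-like, so it suffices to treat $X=f^{-1}(B)$. We use two facts from [L]. A cell-like map between finite-dimensional compacta is a shape equivalence. A Čech-acyclic compactum in $\mathbb S^3$ is cell-like if it is 1-UV, meaning that each neighbourhood contains a smaller one whose loops contract in the larger.

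By the first fact, $Y=f^{-1}(\partial B)$ has the shape of $\mathbb S^2$. Apply Mayer–Vietoris to $X$ and $f^{-1}(\mathbb S^3\setminus\operatorname{int}B)$. The map $\check H^2(Y)\to H^3(\mathbb S^3)$ is onto, hence an isomorphism, and so $X$ is acyclic.

A loop near $X$ bounds a singular disc in $\mathbb S^3$. Cut this disc along a polyhedral surface that lies close to $Y$ and encloses $X$ and the loop. The cut curves contract near $Y$, because $Y$ is 1-UV. Hence $X$ is 1-UV. ∎

## 3. The cutting construction

Let $\mathbb T=\mathbb R^{n-1}/\mathbb Z^{n-1}$. Fix a smooth orientation-preserving embedding $\chi:\mathbb T\times[-2,2]\to B_1$ such that each $S_s=\chi(\mathbb T\times\{s\})$ bounds a domain $D_s$ containing a fixed ball $B_\rho$. These domains are discs if $n=2$ and solid tori if $n=3$.

**Proposition 5.** *There is $\kappa>0$ with the following property. Let $\delta\le\kappa$ with $1/\delta\in\mathbb N$. Let $g$ be admissible and $L$-tame, with $g=\mathrm{id}$ outside an open set $O$ (possibly $O=\mathbb R^n$). Suppose*
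$$|g(x)-x|\le\kappa\min\{\delta,\operatorname{dist}(x,O^c)\}\ \text{ on }\overline B_2,\qquad\mathcal E:=\int_OV(\nabla g)\,\omega<\infty.$$
*Let $0\le\phi\in L^1(B_1)$. Then there are $s\in[-1,1]$ and $\hat g\in W^{1,p}_{loc}$ such that, with $N=\chi(\mathbb T\times(s-20\delta,s+20\delta))$:*

*(a) $\hat g=g$ outside $N$, and $\hat g=\mathrm{id}$ on $S_s$.*

*(b) With $C=C(W,L)$,*
$$\int_{N\cap\{\hat g\ne\mathrm{id}\}}V(\nabla\hat g)\le C\delta\mathcal E,\qquad\int_N\phi\le C\delta\int_{B_1}\phi.$$

*(c) If $|O\cap B_1|\le\kappa\delta^n$, then $\hat g$ is admissible and maps each open side of $S_s$ into itself.*

In the proof, constants in geometric estimates depend only on $\chi$, and $\kappa$ is chosen last. By (2.2), $|g|\ge3/2$ outside $B_2$.

### Step 1. Choice of a grid

For $\mathbf a=(\mathbf a',s)\in\mathbb T\times[-1,1]$, use the coordinates $\xi=(\xi_1,\dots,\xi_{n-1},t)\mapsto\chi(\mathbf a+\delta\xi)$ on $N$. *Cells* are the closed unit cubes of the integer grid. Let $\Sigma$ be the set of points with at least two integer coordinates, and put $\Sigma_j=\Sigma\cap\{|t|\le j\}$. Let $c_\tau\in\mathbb R^n$ be the centre of the cell $\tau$, and set
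$$K(x)=\sum_\tau(1+|x-c_\tau|/\delta)^{-2n}.$$
Then $K\le C$ everywhere and $K\ge c$ on $N$.

There are $O(\delta^{1-n})$ cells, so the average of $K(x)$ over $\mathbf a$ is at most $C\delta\,\omega(x)$. By Fubini's theorem and Markov's inequality we can fix $\mathbf a$ so that the estimate for $\phi$ in (b) holds and
$$\int_OV(\nabla g)K\le C\delta\mathcal E.\tag{3.1}$$

From now on, lengths in $N$ are measured in grid coordinates unless stated otherwise. By (2.1), this change of coordinates alters $V(\nabla g)$ by a bounded factor.

If $n=3$, the same averaging lets us require that $g$ is absolutely continuous on the edges of $\Sigma_2$, with
$$\delta^3\int_{\Sigma_2\cap O}(1+|\partial g|)\,d\mathcal H^1\le C\delta\mathcal E.\tag{3.2}$$
Here $\partial g$ is the derivative along the edge.

In case (c), the average number of vertices of $\Sigma_2$ in $O$, and the average length of $\Sigma_2\cap O$, are at most $C\kappa$. In that case we also require
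$$O\text{ contains no vertex of }\Sigma_2,\qquad\mathcal H^1(\Sigma_2\cap O)\le C\kappa.\tag{3.3}$$

Finally let $r=C\kappa\min\{1,\operatorname{dist}(x,O^c)/\delta\}$, where the distance is Euclidean. In grid coordinates, $r$ is $C\kappa$-Lipschitz and $|g-\mathrm{id}|\le r$. For small $\kappa$, the function $r$ changes by at most a factor $2$ over any of the distances $Cr$ that occur below.

### Step 2. Making the map respect $\Sigma$

We construct admissible maps $g_1$ and $g_2=\psi\circ g_1$, equal to $g$ outside $\{|t|<3\}$, and a set $O'$ with $O\subset O'\subset O\cup N$. They will have the following properties.

1. $|g_1-\mathrm{id}|\le Cr$ on $N$, and $g_1(\Sigma_1)\subset\Sigma$.
2. The map $\psi$ moves points by at most $C\kappa$. It maps each cell, each closed face, and the closure of the complement of each cell into itself. It is injective off $\Sigma$, and $\psi^{-1}(\Sigma)=\Sigma$. For each vertex $v\in\Sigma_1$ it maps $\Sigma\cap\overline B(v,C_1r(v))$ to $v$. The constant $C_1$ is fixed in Step 4.
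3. $g_1=\psi=\mathrm{id}$ off $O'$, and $\int_{N\cap O'}V(\nabla g_2)\,dx\le C\delta\mathcal E$.
4. In case (c), for all but countably many $z\in\Sigma_2$, the fibre $g_2^{-1}(z)$ is a single point of $\Sigma\setminus O$.

**The case $n=2$.** Here $\Sigma$ is the set of vertices. Near each $v\in\Sigma_1\cap O$, compose $g$ with the uniformly bi-Lipschitz map
$$z\mapsto z+(v-g(v))\Big(1-\frac{|z-g(v)|}{2r(v)}\Big)_+.$$
This defines $g_1$. Take $\psi=\mathrm{id}$ and $O'=O$.

**The case $n=3$: radial collapse.** We treat the three coordinate directions in turn. Let $f$ be the current map, initially $g$, so that $|f-\mathrm{id}|\le Cr$. Consider a grid line in the current direction that contains edges of $\Sigma_1$, and let $\Gamma$ be the union of these edges. Use coordinates $z=(z',z'')\in\mathbb R^2\times\mathbb R$ in which the line is $\{z'=0\}$. Define
$$Z=\{(\lambda z',z''):z\in f(\Gamma),\ 0\le\lambda\le1\},$$
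$$m(z)=\min\Big\{1,\frac{\operatorname{dist}(z,Z)}{r(0,z'')}\Big\},\qquad\pi(z)=(m(z)z',z''),$$
with $m=1$ where $r(0,z'')=0$.

If $m(z)<1$, then $|z'|\le Cr(0,z'')$. Hence $\pi$ is $C$-Lipschitz, $|\pi-\mathrm{id}|\le Cr$, and $\{m<1\}\subset O$. The sets $\{m<1\}$ belonging to distinct parallel lines are disjoint. Also $\pi(\Sigma)\subset\Sigma$ and $\pi(f(\Gamma))\subset\Sigma$.

The contractions $(z',z'')\mapsto(\lambda z',z'')$ map $Z$ into itself. So $m$ is nondecreasing along rays perpendicular to the line, and
$$\det\nabla\pi=m\,(m+z'\cdot\nabla_{z'}m)\ge m^2.$$
Replacing $m$ by $\max\{m,\lambda\}$ and letting $\lambda\to0$ shows that $\pi$ is a uniform limit of homeomorphisms.

We next estimate $|\{m<\lambda\}|$ for $0<\lambda\le1$. Let $J$ be a component of the intersection of $O$ with an edge of $\Gamma$, and let $\ell_J$ be the length of the curve $f|_J$. On $J$ we have $r\le C\kappa|J|$. Every point of $\{m<\lambda\}$ lies within $\lambda|J|$ of the part of $Z$ generated by some such $J$. Cover $f(J)$ by at most $1+\ell_J/(\lambda|J|)$ balls of radius $\lambda|J|$. Each ball contributes a volume at most $C\lambda^2|J|^3$. Since $|J|\le1$, we get $|\{m<\lambda\}|\le C\lambda\sum_J(|J|+\ell_J)$. As $f$ is $g$ followed by a $C$-Lipschitz map,
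$$\int_{\{m<1\}}m^{-1/2}\le C\int_{\Gamma\cap O}(1+|\partial g|).\tag{3.4}$$

Distinguishing whether or not $\det\nabla f\le m(f)^{1/4}$, we obtain
$$|\log m(f)|^a\le C|\log\det\nabla f|^a+C\,m(f)^{-1/2}\det\nabla f.$$
So (W3) gives
$$V(\nabla(\pi\circ f))\le CV(\nabla f)+C\big(m^{-1/2}1_{\{m<1\}}\big)(f)\,\det\nabla f.\tag{3.5}$$
Since $f$ is a.e. injective, (3.4) bounds the integral of the last term.

Compose $f$ with the maps $\pi$ for all lines in the current direction. After the three directions we obtain $g_1$, and property 1 holds.

**The case $n=3$: axial collapse.** Write an edge of $\Sigma_2$ as $\{0\}\times[0,1]$. In case (c), let $Y$ be its intersection with $O$. Otherwise let $Y$ consist of its points at distance less than $C_1r(v)$ from an endpoint $v$. In both cases $Y\subset O$ and $|Y|\le C\kappa$. Put
$$k(u)=\frac{|[0,u]\setminus Y|}{1-|Y|}-u.$$
Then $|k'|\le1$ and $|k(u)|\le\min\{u,1-u,|Y|\}$. On $\{10|z'|<|k(z'')|\}$ set
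$$m=\frac{10|z'|}{|k(z'')|},\qquad\psi(z)=\big(z',\ z''+(1-m)^2k(z'')\big).$$
These regions are disjoint for different edges. Let $O'$ be their union with $O$, and put $\psi=\mathrm{id}$ and $m=1$ outside the regions.

The map $\psi$ is $C$-Lipschitz, and
$$\det\nabla\psi=1+(1-m^2)k'\ge m^2.$$
On the edge it is monotone and collapses each component of $Y$ to a point. Replacing $k$ by $(1-\lambda)k$ shows that $\psi$ is a uniform limit of homeomorphisms. Property 2 follows from the formula.

For each edge, $\int_{\{m<1\}}m^{-1/2}\le C|Y|^2$, and (3.5) holds with $\psi$ in place of $\pi$. Summing over lines and edges, and using (3.1), (3.2) and (3.4), gives property 3.

In case (c), all but countably many points of an edge have exactly one preimage $x$ under $\psi$, and this $x$ lies outside $O$. Then $r(x)=0$. If $g_1(x')=x$, then $|x'-x|\le Cr(x')\le C\kappa|x'-x|$, so $x'=x$. This is property 4.

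### Step 3. A branched covering

**A folded square.** In $[0,1]^2$ mark the points
$$P_i=(i/3,0)\ \ (0\le i\le3),\qquad Q_0=(0,1),\qquad Q_1=(1,1),\qquad M=\tfrac12(P_1+Q_0).$$
The segments $Q_0P_1$ and $Q_0P_2$ cut the square into three polygons. Each has four marked vertices:
$$(P_0,P_1,M,Q_0),\qquad(P_2,P_1,M,Q_0),\qquad(P_2,P_3,Q_1,Q_0).$$
Map each polygon onto $[0,1]^2$ by a piecewise affine homeomorphism that sends the listed vertices to $(0,0),(1,0),(1,1),(0,1)$ and is affine between consecutive ones.

Together these maps form a continuous map $\beta_0$. It is the identity on the top, left and right sides. On the bottom it is the triple fold $P_0,P_1,P_2,P_3\mapsto0,1,0,1$. Extend both $\beta_0$ and the triple fold so that they commute with integer horizontal translations.

**A folded layer.** Let $F_0$ be the identity of $\mathbb R^{n-1}$. Let $F_{l+1}$ be $F_l$ followed by the triple fold in the coordinate $i(l)$, where $i(l)$ cycles through $1,\dots,n-1$. Put $t_l=3^{-l/(n-1)}$. Define $\beta$ on the slab $t_{l+1}\le t\le t_l$ as follows.

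- On the upper half, rescale $t$ increasingly onto $[0,1]$, apply $F_l$ horizontally, and then apply $\beta_0$ in the variables $(\xi_{i(l)},t)$.
- On the lower half, rescale $t$ decreasingly onto $[0,1]$ and apply $F_{l+1}$ horizontally.

Set $\beta=\mathrm{id}$ for $t\ge1$, and extend to $t<0$ by reflection.

The map $\beta$ is continuous on $N\setminus S_s$. This set is divided, face to face, into polyhedral *tiles*, each mapped homeomorphically onto a cell. For $|t|\ge1$ the tiles are the cells themselves, and we count them as having level $0$. A tile in slab $l$ has level $l$. Its size is comparable to $t_l$, and $t_l\beta$ is uniformly bi-Lipschitz on it. At most $Ct_l^{1-n}$ tiles of level $l$ map to a given cell.

**Removing the folds.** For small $\delta$, each cell $\tau\subset\mathbb R^n$ is star-shaped about $c_\tau$. In Euclidean coordinates its radial function $R$ is comparable to $\delta$ and is $C\delta$-Lipschitz. The reflection
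$$J_\tau(c_\tau+u\theta)=c_\tau+R(\theta)^2\theta/u\qquad(|\theta|=1)$$
maps $\tau$ onto $\overline{\mathbb S^n\setminus\tau}$, fixes $\partial\tau$, and reverses orientation.

On a tile $T$ with cell $\tau$, put $\alpha=\beta$ if $\beta|_T$ preserves orientation, and $\alpha=J_\tau\circ\beta$ otherwise. Then $\alpha:N\setminus S_s\to\mathbb S^n$ is continuous. On a tile of level $l$, in Euclidean coordinates,
$$\nabla\alpha=t_l^{-1}\big(1+|\alpha-c_\tau|/\delta\big)^2P,\tag{3.6}$$
where $P$ takes values in a fixed compact subset of $GL^+$.

Two tiles that share a facet are both mapped with positive orientation. Their images therefore lie locally on opposite sides of the image facet, and $\alpha$ is a local homeomorphism across open facets.

**Local structure.** Call $\hat x\in T$ *near* if $\operatorname{dist}(\alpha(\hat x),\tau)<1/5$. Call it *deep* if $\alpha(\hat x)$ lies outside the closed $1/10$-neighbourhood of $\partial\tau$. Every point is near or deep.

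Let $\hat x$ be near. Let $v$ be a vertex of $\tau$ closest to $\alpha(\hat x)$, and let $\hat v$ be the corresponding vertex of $T$. Let $U$ be the open cube of side $2$ centred at $v$, and put
$$\hat U=\bigcup_{T'\ni\hat v}T'\cap\alpha^{-1}(U).$$
This is an open neighbourhood of $\hat x$. It consists of finitely many pieces glued along faces. Each piece is mapped homeomorphically onto an orthant of $U$, or onto the closure in $U$ of the complement of an orthant. This has two consequences.

**(i)** The map $\alpha:\hat U\to U$ is proper, and is a finite covering over $U\setminus\Sigma_1$.

**(ii)** Suppose a ball $B(z,\varrho)\subset U$ meets only those closed grid faces that contain $z$. Then each component of its preimage in $\hat U$ contains exactly one point over $z$. The only point of $\hat U$ over $v$ is $\hat v$.

### Step 4. The lift

Let $G=\{x:|t|<9,\ g_1(x)\notin\Sigma\}$. This open set has full measure in $\{|t|<9\}$ and is disjoint from $\Sigma_1$. We first join each $x\in G$ to $g_1(x)$ by a short path that avoids $\Sigma_1$.

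For $z\notin\Sigma$, let $d_i$ be the distance from $z_i$ to $\mathbb Z$, and let $d>0$ be the second smallest of the $d_i$. Move each $z_i$ away from its nearest integer until that distance equals
$$\max\{d_i,\ C_*r(z)\min(1,d_i/d)\}.$$
Call the resulting point $z^*$. It depends continuously on $z$. The segment $[z,z^*]$ has length at most $\sqrt n\,C_*r(z)$ and stays at distance at least $d$ from $\Sigma$. Also $\operatorname{dist}(z^*,\Sigma)\ge C_*r(z)$.

Fix a compact subset of $G$, and a homeomorphism $H$ sufficiently close to $g_1$. For $x$ in the compact set and $z=g_1(x)$, follow in order
$$H^{-1}\big([H(x),z]\cup[z,z^*]\big),\qquad[H^{-1}(z^*),z^*],\qquad[z^*,z].$$
The first part avoids $\Sigma_1$, because $H(\Sigma_1)$ is arbitrarily close to $\Sigma$. The second part has length at most $Cr(z)+o(1)$ as $H\to g_1$, with $C$ independent of $C_*$. It therefore avoids $\Sigma$ once $C_*$ is fixed large enough. The whole path depends continuously on $x$ and has diameter at most $C_2r(x)+o(1)$. We now fix $C_1=2C_2$.

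For a near point $\hat x$ over $x$, use (i) to lift this path starting at $\hat x$. Call the endpoint $\hat g_1(\hat x)$. For each fixed $x$, this correspondence is a bijection from the points of $\hat U$ over $x$ to those over $g_1(x)$.

Exhaust $G$ by compact sets and let $H\to g_1$. On each small ball there are only finitely many possible continuous lifts. Hence a diagonal subsequence is locally eventually constant. We obtain a continuous map $\hat g_1$, defined at all near points over $G$, with the same bijection property.

By property 2, the formula $\hat\psi=(\alpha|_T)^{-1}\circ\psi\circ\alpha$ on each tile $T$ defines a continuous map. Put
$$\hat g=\hat\psi\circ\hat g_1\ \text{ at near points over }G,\qquad\hat g=(\alpha|_T)^{-1}\circ g_2\circ\alpha\ \text{ at deep points}.$$
The two definitions agree on their overlap, since a short path lifted from a deep point stays in its tile. Both give $g$ where $|t|\ge3$. We put $\hat g=g$ outside $\{|t|<3\}$.

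**Continuity at the remaining points.** Let $\hat x$ be near, with $x=\alpha(\hat x)$ and $z=g_1(x)\in\Sigma$. All cluster values of $\hat g_1$ at $\hat x$ lie over $z$. For every $\varrho$ slightly larger than $C_2r(x)$, they also lie in the component of $\hat U\cap\alpha^{-1}(B(z,\varrho))$ that contains $\hat x$.

If $z$ is a vertex, or is farther than $C_2r(x)$ from all vertices, then (ii) shows that the cluster value is unique. Otherwise $|z-v|\le C_1r(v)$. If $v\notin\Sigma_1$, then $\alpha$ is the identity there and the cluster value is again unique. If $v\in\Sigma_1$, then $\psi(z)=v$, so $\hat\psi$ sends every cluster value to $\hat v$.

Thus $\hat g$ extends continuously, with $\alpha\circ\hat g=g_2\circ\alpha$. It maps each tile in $\{|t|\le3\}$ into the tiles that touch it. Hence it preserves the two sides of $S_s$, and extends continuously by the identity on $S_s$. This proves (a). Moreover $\hat g=\mathrm{id}$ over the complement of $O'$, since there $r=0$ and $\psi=\mathrm{id}$.

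### Step 5. The energy

Away from $S_s$ and the isolated poles $\alpha^{-1}(\infty)$, the map $g_2\circ\alpha$ is in $W^{1,p}_{loc}$. Locally, $\hat g$ takes values in finitely many closed pieces on which $\alpha$ is bi-Lipschitz. A connected subset $X$ of their union satisfies $\operatorname{diam}X\le C\operatorname{diam}\alpha(X)$. So $\hat g$ is absolutely continuous on almost every line. By (F1), the chain rule gives
$$\nabla\hat g=\nabla\alpha(\hat g)^{-1}\,\nabla g_2(\alpha)\,\nabla\alpha\quad\text{a.e.}$$

Touching tiles have comparable $t_l$. In Euclidean coordinates, $\delta+|g_2(x)-c_\tau|$ is comparable to $\delta+|x-c_\tau|$. This holds on $B_2$ because the displacement is small, and outside $B_2$ because $g$ is tame and $|g|\ge3/2$.

The scalar factors in (3.6) therefore cancel up to a constant, and (2.1) gives $V(\nabla\hat g)\le CV(\nabla g_2)\circ\alpha$. Changing variables on a tile of level $l$,
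$$\int_{T\cap\{\hat g\ne\mathrm{id}\}}V(\nabla\hat g)\le Ct_l^n\int_{O'}V(\nabla g_2)\,(1+|x-c_\tau|/\delta)^{-2n}\,dx.$$
Since $\sum_lt_l^n\,t_l^{1-n}<\infty$, the sum over all tiles is at most $C\int_{O'}V(\nabla g_2)K$. By (3.1) and property 3, this is at most $C\delta\mathcal E$.

In particular $\nabla\hat g\in L^p(N)$. As $\hat g$ is continuous, it is Sobolev across $S_s$ and the poles. This proves (b).

### Step 6. Admissibility

If $n=2$, then $\hat g$ is proper and has degree one, so it is admissible.

Let $n=3$ and assume the hypothesis of (c). Fibres over $S_s$ are single points. If $\hat z$ is deep, or lies outside $\{|t|\le3/2\}$, then $\hat g^{-1}(\hat z)$ is homeomorphic to a fibre of $g_2$ by construction.

For any other $\hat z$, put $z=\alpha(\hat z)$. Suppose first that $z\notin\Sigma$. By the bijection property, $\alpha$ maps the compact set $\hat g^{-1}(\hat z)$ bijectively, hence homeomorphically, onto $g_2^{-1}(z)$. This set is cell-like.

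Suppose next that $z\in\Sigma_2$ is neither a vertex nor exceptional in property 4. A preimage $\hat x$ of $\hat z$ lies over a uniquely determined point $x\in\Sigma\setminus O$. Since $r(x)=0$, we have $\hat z=\hat\psi(\hat x)$. So $\hat x$ lies on the same open edge of the tiling as $\hat z$, and is unique.

Only countably many $\hat z$ remain. The map $\hat g$ has degree one, so it is surjective. Lemma 4 and (F2) finish the proof. ∎

## 4. Reduction to globally defined maps

Proposition 5 needs a map defined on all of $\mathbb R^n$. In (D) such a map is given. In (P) we construct one.

**Lemma 6.** *Let $n=2$ and $p>2$. For each $M$ there is $L$ with the following property. If $\int_{B_{50}}V(\nabla y)\le M$ and $|y-\mathrm{id}|\le1$ on $B_{50}$, then $y|_{B_{10}}$ extends to an admissible $L$-tame map $g$ with $\int V(\nabla g)\,\omega\le L$.*

*Proof.* Rescale so that $|y-\mathrm{id}|\le1/10$ on $B_5$. We must keep $y$ on $B_1$.

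Put $\rho_j=4-2^{-j}$ for $j\ge0$. By Morrey's inequality there are dyadic numbers $h_j=c2^{-q_1j}$ such that $y$ oscillates by less than $2^{-j}/10$ on squares of side $h_j$. Take the union of the closed dyadic squares of side $h_j$ that meet $\{|y|\le\rho_j\}$. Take the component of its interior that contains $0$, and let $\Gamma_j$ be the outer boundary of this component.

The $\Gamma_j$ are disjoint nested lattice Jordan curves surrounding $B_2$. On $\Gamma_j$ we have
$$\rho_j<|y|\le\rho_j+2^{-j}/10,$$
and $y|_{\Gamma_j}$ winds once around $0$.

Let $A_j$ be the annulus between $\Gamma_j$ and $\Gamma_{j+1}$. The degree of $y|_{A_j}$ vanishes on $\{|z|<\rho_j\}$ and on $\{|z|>\rho_{j+1}+2^{-j}/20\}$. By (F1), $y(A_j)$ misses these open sets. Hence $4-|y|$ is comparable to $2^{-j}$ on $A_j$.

Cut $A_j$ by two horizontal lattice segments, running outwards from a leftmost and a rightmost vertex of $\Gamma_j$. This gives two lattice Jordan domains with at most $Ch_{j+1}^{-2}$ edges. Parametrize the four boundary arcs of each at constant speed over the sides of a square. These parametrizations are bi-Lipschitz, with constants bounded by a fixed power of $1/h_{j+1}$.

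By [DP], a $\lambda$-bi-Lipschitz map of the boundary of a square into the plane extends to a $C\lambda^4$-bi-Lipschitz map of the square. So $A_j$ is parametrized by a standard annulus, with derivative and inverse derivative bounded by $C2^{q_2j}$. We make consecutive parametrizations agree on $\Gamma_j$ by interpolating the angular variable linearly across the annulus. This only increases $q_2$.

Let $\Gamma_{-1}=\partial[-1,1]^2$, and treat the annulus between $\Gamma_{-1}$ and $\Gamma_0$ in the same way. For any $k\ge1$ we obtain an orientation-preserving homeomorphism $\Phi$ from the union of the interiors of the $\Gamma_j$ onto $\mathbb R^2$, with these properties:

- $\Phi$ is the identity on $[-1,1]^2$;
- for $j\ge0$, it maps $\Gamma_j$ to the circle of radius $3\cdot2^{kj}$;
- $|(2^{-kj}\nabla\Phi)^{\pm1}|\le C_k2^{q_2j}$ on $A_j$.

Let $\Psi(z)=z\max\{1,(4-|z|)^{-k}\}$ on $B_4$. Then $|(2^{-kj}\nabla\Psi)^{\pm1}|\le C_k2^j$ on $y(A_j)$.

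The map $g=\Psi\circ y\circ\Phi^{-1}$ equals $y$ on $B_1$, and $|g(x)|$ is comparable to $|x|$ for $|x|\ge1/5$. It has degree one, so it is admissible. By (2.1),
$$\int_{\Phi(A_j)}V(\nabla g)\,\omega\le C_k\,2^{q_3j}\,2^{2kj}\,2^{-4kj}M,$$
with $q_3$ independent of $k$. Choose $k>q_3$ and sum over $j$. ∎

We also need an observation about blow-ups in (D). Let $y$ belong to that class, and let $\mu$ be a Radon measure with $\int\omega\,d\mu<\infty$. Suppose $y$ is differentiable at $x_0$, with $A=\nabla y(x_0)\in GL^+$, and $\mu$ has finite density at $x_0$. Put
$$y_r(x)=r^{-1}A^{-1}\big(y(x_0+rx)-y(x_0)\big).\tag{4.1}$$
Then there is $L$ such that, for all $r\le1$,
$$y_r\text{ is }L\text{-tame},\qquad r^{-n}\int\omega\Big(\frac{x-x_0}r\Big)\,d\mu\le L.\tag{4.2}$$
Indeed, $x_0$ is isolated in its fibre. The fibre is connected, so it equals $\{x_0\}$. Hence $|y(x)-y(x_0)|$ is comparable to $|x-x_0|$ on all of $\mathbb R^n$. The integral bound follows by summing over dyadic annuli.

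## 5. Proof of Theorem 2

By (F1), $y_k\to y$ locally uniformly. In (D) the convergence is uniform on $\mathbb R^n$. The nonnegative Jacobians converge weakly in $L^1_{loc}$; for $p=n$ see [Mü]. By (W1), $W(F)\ge h(\det F)$ for some convex $h\ge0$ with $h(0^+)=\infty$. Hence $\det\nabla y>0$ a.e.

In (D), the map $y$ is again a uniform limit of homeomorphisms. The proof of (4.2) uses only this and the boundary condition, so (4.2) applies to $y$.

Pass to a subsequence that realizes the lower limit and satisfies $V(\nabla y_k)\,dx\overset{*}{\rightharpoonup}\mu$. It suffices to prove that, for a.e. $x_0\in\Omega$,
$$\lambda:=\frac{d\mu}{dx}(x_0)\ge V(A),\qquad A=\nabla y(x_0).$$

At a.e. $x_0$, the rescalings of $\mu$ converge to $\lambda\,dx$. A diagonal choice of $r_j\to0$ and $k_j\to\infty$ gives maps
$$g_j(x)=r_j^{-1}A^{-1}\big(y_{k_j}(x_0+r_jx)-y(x_0)\big)$$
such that, on $B_{60}$, $g_j\to\mathrm{id}$ uniformly and $V(A\nabla g_j)\,dx\overset{*}{\rightharpoonup}\lambda\,dx$.

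We may assume that the $g_j$ are admissible and $L$-tame, with $\int V(\nabla g_j)\,\omega\le L$ for a fixed $L$. In (D) this follows from (4.2), by taking $k_j$ large. In (P) we use Lemma 6 to redefine $g_j$ outside $B_{10}$.

Fix $\delta$. For large $j$, apply Proposition 5 with $O=\mathbb R^n$. Since $\hat g_j=\mathrm{id}$ on $\partial D_{s_j}$, quasiconvexity gives
$$V(A)|D_{s_j}|\le\int_{D_{s_j}}V(A\nabla\hat g_j)\le\int_{D_{s_j}}V(A\nabla g_j)+C\delta.$$
Along a subsequence $s_j\to s$, and we get $V(A)|D_s|\le\lambda|D_s|+C\delta$. Here $|D_s|\ge|B_\rho|$, and $C$ is independent of $\delta$. Let $\delta\to0$. ∎

## 6. Cutting at quadratic cost

Define
$$e_A(F)=\min\{1,|F-A|^2\}\,V(F),\qquad e=e_I.$$
For $A$ in a compact subset of $GL^+$, the quantity $e_A(F)$ is comparable to $e(A^{-1}F)$ and controls $|F-A|^2+|F-A|^p$. Also $V\le C(1+e_A)$, and $e_{A'}\le C(e_A+|A'-A|^2)$ for $A'$ in the same compact set.

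**Lemma 7.** *Let $R\ge3$ and $L\ge1$. There is $C$ such that, for each small $\delta$ with $1/\delta\in\mathbb N$, there is $\varepsilon_0>0$ with the following property. Let $y=\mathrm{id}+u$ be admissible and $L$-tame, and let $w\in C^1(\overline B_1;\mathbb R^n)$. Put*
$$E=\int_{B_{2R}}\big(e(\nabla y)+|u|^2\big),\qquad\mathcal T=\int_{\{|x|>R,\ u\ne0\}}V(\nabla y)\,\omega.$$
*Suppose $\mathcal T<\infty$ and $E+\|w\|_{C^1}\le\varepsilon_0$. Then there are $s$ and $N$ as in Proposition 5, and an admissible map $\hat y$, such that $\hat y=y$ off $N$, $\hat y=\mathrm{id}+w$ on $S_s$, and*
$$\int_N\big(e(\nabla y)+e(\nabla\hat y)\big)\le C\delta\big(E+\mathcal T+\|\nabla w\|_\infty^2\big)+C\delta^{-2}\int_{B_1}|u-w|^2.\tag{6.1}$$
*Moreover, let $Z$ be an orientation-preserving diffeomorphism of $\mathbb R^n$ equal to $\mathrm{id}+w$ on $S_s$. Then using $\hat y$ on either side of $S_s$, and $Z$ on the other, gives an admissible map.*

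*Proof.* Let $v=\zeta u$, where $\zeta$ is a cutoff equal to $1$ on $B_R$ and supported in $B_{2R}$. Poincaré's inequality gives $\int(|\nabla v|^2+|\nabla v|^p)\le CE$.

Let $\mathcal M$ be the maximal operator. For a small constant $\lambda$, put
$$O_1=\{\mathcal M(|\nabla v|^p)>\lambda^p\},\qquad O=O_1\cup\{|x|>R,\ u\ne0\}.$$
Lipschitz truncation [AF1] gives a $C\lambda$-Lipschitz map $\ell$, equal to $v$ off $O_1$, with
$$|O_1|+\int|\nabla\ell|^2\le C_\lambda E.$$
The map $g=(\mathrm{id}+\ell)^{-1}\circ y$ is admissible, equals the identity off $O$, and is $2L$-tame if $\varepsilon_0$ is small. It satisfies
$$\int_OV(\nabla g)\,\omega\le C(E+\mathcal T).$$

Let $x\in O\cap\overline B_2$. Let $x_0$ be a nearest point of $O^c$, and put $d=|x-x_0|$. Then $d\le C|O_1|^{1/n}\le\delta^2$ if $\varepsilon_0$ is small. The mean of $|\nabla y-I|^p$ over $B_{2d}(x_0)$ is at most $\lambda^p$. By rescaling and the equicontinuity in (F1),
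$$|u(x)-u(x_0)|\le o(1)\,d\qquad\text{as }\lambda\to0,$$
uniformly in $y$. We can therefore fix $\lambda$, depending only on $\kappa$ and $p$, so that
$$|u-\ell|+|g-\mathrm{id}|\le\kappa\operatorname{dist}(\cdot,O^c)\le\kappa\delta^2\quad\text{on }\overline B_2.$$

For small $\varepsilon_0$, all of Proposition 5 now applies, including (c). Use it with $\phi=e(\nabla y)+|\nabla\ell|^2$.

Let $\eta$ be a cutoff equal to $1$ on $S_s$ and supported in $\{|t|\le1\}$, with Euclidean gradient at most $C/\delta$. Put
$$\Psi=\mathrm{id}+(1-\eta)\ell+\eta w,\qquad\hat y=\Psi\circ\hat g.$$
By (F1), $\|u\|_{L^\infty(B_1)}\to0$ as $\varepsilon_0\to0$. So we may assume that $\Psi-\mathrm{id}$ is $\frac12$-Lipschitz. Then $\hat y$ is admissible and has the required values.

On $\{\hat g\ne\mathrm{id}\}$ we have $e(\nabla\hat y)\le CV(\nabla\hat g)$. Almost everywhere on $\{\hat g=\mathrm{id}\}$ we have
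$$e(\nabla\hat y)\le C\big(|\nabla\ell|^2+|\nabla w|^2+\delta^{-2}|\ell-w|^2\big).$$
Since $\int_{B_1}|\ell-u|^2\le\delta^4|O_1|$, Proposition 5(b) gives (6.1).

Finally, $\Psi(S_s)=Z(S_s)$, so $\hat y$ and $Z$ map corresponding sides of $S_s$ onto the same sets. Each fibre of a glued map is thus a point or a fibre of $\hat y$, and (F2) applies. ∎

## 7. Regularity

In this section $W$ is $C^2$ and strongly quasiconvex on an open set $\mathcal U\subset GL^+$. Put
$$W_A(F)=W(F)-W(A)-DW(A):(F-A).$$
Considering small and large $|F-A|$ separately, we find, locally uniformly in $A\in\mathcal U$,
$$|W_A|\le Ce_A,\qquad e_A(F)\le W_A(F)+C|F-A|^2.$$
With (1.1), this gives
$$\int e_A(\nabla g)\le C\int W_A(\nabla g)\tag{7.1}$$
whenever $g-Ax$ is constant outside a ball.

Let $\Lambda=3/\rho$. For an admissible map $y$, define the excess
$$\mathfrak E(x_0,r,A)=\inf_g\ r^{-n}\int_{\mathbb R^n}e_A(\nabla g).$$
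The infimum is over admissible $g$ such that $g=y$ on $B_r(x_0)$ and $g-Ax$ is constant outside $B_{\Lambda r}(x_0)$. Building an extension into the excess lets us apply Lemma 7 at every scale with $\mathcal T=0$.

**Lemma 8.** *For each compact $\mathcal K\subset\mathcal U$ there is $C_0$ such that, for each $\theta\in(0,1/8)$, there is $\varepsilon_1>0$ with the following property. Let $y$ be admissible, and a local minimizer in $B_r(x_0)$ among admissible maps, with load $b$. Suppose $A\in\mathcal K$ and*
$$\mathfrak E(x_0,r,A)+r\|b\|_\infty<\varepsilon^2\le\varepsilon_1^2.$$
*Then there is $A'$ with $|A'-A|\le C_0\varepsilon$ and $\mathfrak E(x_0,\rho\theta r,A')\le C_0\theta^2\varepsilon^2$.*

*Proof.* Arguing by contradiction, it suffices to prove the conclusion along a subsequence of any sequence $y_k,A_k,b_k$ with $\varepsilon_k\to0$.

Rescale so that $x_0=0$ and $r=1$. The integrands $W(A_k\,\cdot)$ satisfy our hypotheses uniformly, and a subsequence converges in $C^2$ near $I$. We may thus take $A_k=I$, and we suppress the dependence of $W$ on $k$.

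After translating the target, choose extensions $g_k=\mathrm{id}+\varepsilon_ku_k$ with $u_k=0$ outside $B_\Lambda$ and $\int e(\nabla g_k)\le C\varepsilon_k^2$. Along a subsequence, $u_k\to u$ weakly in $W^{1,2}$ and strongly in $L^2$. By (F1), $g_k\to\mathrm{id}$ uniformly.

*The limit equation.* For $\varphi\in C_c^\infty(B_{1/2};\mathbb R^n)$, the map $(\mathrm{id}+\varepsilon_k\varphi)\circ y_k$ is a competitor, by (2.2). Hence
$$\int_{B_1}\Big[W_I\big((I+\varepsilon_k\nabla\varphi(g_k))\nabla g_k\big)-W_I(\nabla g_k)\Big]\ge-C\varepsilon_k^3.$$
On $\{|\nabla g_k-I|>\sigma\}$, (W2) bounds the integrand by $C_\sigma\varepsilon_ke(\nabla g_k)$. This set therefore contributes $O(\varepsilon_k^3)$. On its complement we use Taylor's formula.

Divide by $\varepsilon_k^2$, let $k\to\infty$, and then let $\sigma\to0$. With $\mathbb C$ the limiting Hessian at $I$, we obtain
$$\int\mathbb C[\nabla u,\nabla\varphi]+\tfrac12\mathbb C[\nabla\varphi,\nabla\varphi]\ge0.$$
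Replacing $\varphi$ by small multiples of $\pm\varphi$ shows that $\operatorname{div}(\mathbb C\nabla u)=0$ in $B_{1/2}$. By (1.1), this system satisfies the strict Legendre–Hadamard condition. So $u$ is smooth there, and $|\nabla u|+|\nabla^2u|\le C$ on $B_{1/4}$.

*Comparison.* Let $P$ be the first-order Taylor polynomial of $u$ at $0$. Let $\zeta$ be a cutoff equal to $1$ on $B_\theta$ and supported in $B_{2\theta}$. Put
$$A'_k=I+\varepsilon_k\nabla u(0),\qquad Z_k=\mathrm{id}+\varepsilon_k\big(P+\zeta(u-P)\big).$$
For large $k$, the map $Z_k$ is a diffeomorphism, and
$$\int|W_{A'_k}(\nabla Z_k)|\le C\theta^{n+2}\varepsilon_k^2.\tag{7.2}$$

Apply Lemma 7 to $g_k(\theta\,\cdot)/\theta$, with $R=\Lambda/\theta$ and $w=\varepsilon_ku(\theta\,\cdot)/\theta$. Here $\mathcal T=0$. Let $\delta=\delta_k\to0$ slowly enough, and scale back. Since $u_k\to u$ in $L^2$, we obtain maps $\hat g_k$, domains $D_k$ with $B_{\rho\theta}\subset D_k\subset B_\theta$, and layers $N_k\subset B_\theta\setminus B_{\rho\theta}$, such that $\hat g_k=Z_k$ on $\partial D_k$ and
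$$\int_{N_k}\big(e_{A'_k}(\nabla g_k)+e_{A'_k}(\nabla\hat g_k)\big)=o(\varepsilon_k^2).\tag{7.3}$$

Let $v_k$ equal $Z_k$ in $D_k$ and $\hat g_k$ outside. Let $g'_k$ equal $\hat g_k$ in $D_k$ and $Z_k$ outside. Both are admissible.

The map equal to $v_k$ in $B_1$ and to $y_k$ outside is also admissible. Indeed, by (2.2), its fibres over $B_{1/2}$ are fibres of $v_k$, and its other fibres are fibres of $y_k$. It is therefore a competitor for $y_k$.

The change in the load term is $o(\varepsilon_k^2)$, because $\|b_k\|_\infty\le C\varepsilon_k^2$ and $v_k-y_k\to0$ in $L^1(B_1)$. Minimality and (7.3) give
$$\int_{D_k}W_{A'_k}(\nabla\hat g_k)\le\int_{D_k}W_{A'_k}(\nabla Z_k)+o(\varepsilon_k^2).$$
By (7.1) and (7.2),
$$\int e_{A'_k}(\nabla g'_k)\le C\theta^{n+2}\varepsilon_k^2+o(\varepsilon_k^2),$$
with $C$ independent of $\theta$. The map $g'_k$ equals $y_k$ on $B_{\rho\theta}$ and is affine, with gradient $A_k'$, outside $B_{2\theta}$. So it may be used in the definition of $\mathfrak E(0,\rho\theta,A'_k)$, and the lemma follows. ∎

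**Proposition 9 ($\varepsilon$-regularity).** *Given $A\in\mathcal U$, $L\ge1$ and $\eta>0$, there is $\varepsilon>0$ with the following property. Let $y$ be admissible and $L$-tame, with $\int V(\nabla y)\,\omega\le L$. Let $Ay$ be a local minimizer in $B_1$ among admissible maps, with load $b$. If*
$$\int_{B_6}\big(e(\nabla y)+|y-x|^2\big)+\|b\|_\infty\le\varepsilon,$$
*then $\|\nabla y-I\|_{C^{0,1/4}(B_{\rho/4})}\le\eta$.*

*Proof.* Apply Lemma 7 with $R=3$ and $w=0$, and replace $\hat y$ by the identity outside $D_s$. The resulting admissible map $g$ equals $y$ on $B_\rho$ and the identity outside $B_1$. It satisfies
$$\int e(\nabla g)\le C\delta+C\delta^{-2}\varepsilon.$$
Choose first $\delta$ and then $\varepsilon$. For any prescribed small $\varepsilon_2$, the excess of $Ay$ then satisfies
$$\mathfrak E(x,\rho/2,A)+\|b\|_\infty<\varepsilon_2^2\qquad\text{for all }x\in B_{\rho/2}.$$

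Let $\mathcal K\subset\mathcal U$ be a compact neighbourhood of $A$. Choose $\theta$ so that $\sigma=\rho\theta$ satisfies $C_0\theta^2+\sigma<\sigma^{1/2}$. Put $r_j=\sigma^j\rho/2$. Iterating Lemma 8 gives matrices $A_j$ with
$$\mathfrak E(x,r_j,A_j)+r_j\|b\|_\infty<\sigma^{j/2}\varepsilon_2^2,\qquad|A_{j+1}-A_j|\le C_0\sigma^{j/4}\varepsilon_2.$$
The $A_j$ stay in $\mathcal K$ if $\varepsilon_2$ is small. The excess controls the mean of $|A\nabla y-A_j|^2$ over $B_{r_j}(x)$. Campanato's criterion now gives $\|\nabla y-I\|_{C^{0,1/4}(B_{\rho/4})}\le C\varepsilon_2$. ∎

**Proof of Theorem 1.** Almost every $x_0\in\Omega$ is a point of differentiability of $y$, with $A=\nabla y(x_0)\in GL^+$, and is a Lebesgue point of both $\nabla y$ and $V(\nabla y)$.

At such a point, the rescalings $y_r$ of (4.1) converge locally uniformly to the identity, and $\int_{B_{50}}e(\nabla y_r)\to0$. The rescaled loads are $O(r)$. In (D), the remaining hypotheses of Proposition 9 follow from (4.2) with $\mu=V(\nabla y)\,dx$. In (P), they hold for the extensions given by Lemma 6.

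Hence $y$ is $C^{1,1/4}$ near $x_0$, with gradient close to $A$. Let $\Omega_0$ be the union of these neighbourhoods. On a small ball about any point of $\Omega_0$, the map $y$ is a diffeomorphism onto its image. Small smooth variations supported in that ball stay in the class, by (F2). This gives the Euler–Lagrange equations. Higher regularity follows from difference quotients and Schauder estimates. ∎

## 8. Proof of Theorem 3

We first check strong quasiconvexity near $I$. Let $H=F-I$, and let $H^a$ be its anticonformal part. Then
$$\operatorname{dist}^2(F,SO(2))\ge|H^a|^2,\qquad|H^a|^2+\det H=\tfrac12|H|^2.$$
So $\widetilde W(F)=W(F)+c\det(F-I)$ vanishes at $I$ and satisfies $\widetilde W(F)\ge\frac c2|F-I|^2$. For $A$ close to $I$, it follows that
$$\widetilde W(F)-\widetilde W(A)-D\widetilde W(A):(F-A)\ge\tfrac c4|F-A|^2\quad\text{for all }F.$$
For $F$ near $I$ this comes from the Hessian bound $D^2\widetilde W(I)\ge c$. For other $F$ it comes from the quadratic lower bound. The determinant is a null Lagrangian, so $W$ is strongly quasiconvex on a neighbourhood $\mathcal U$ of $I$.

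Put $\tilde y_\varepsilon=R_\varepsilon^T(y_\varepsilon-c_\varepsilon)=\mathrm{id}+\varepsilon u_\varepsilon$. By [MM, Lemma 3.1], $\int_\Omega W(\nabla y_\varepsilon)\le C\varepsilon^2$ and $\|u_\varepsilon\|_{W^{1,2}}\le C$. Hence $\int_\Omega e(\nabla\tilde y_\varepsilon)\le C\varepsilon^2$, and $\tilde y_\varepsilon\to\mathrm{id}$ locally uniformly. By frame indifference, $\tilde y_\varepsilon$ is a local minimizer with load $\varepsilon R_\varepsilon^Tb$.

Let $\Omega'\Subset\Omega''\Subset\Omega$. Apply Lemma 6 and Proposition 9 on finitely many fixed balls. This shows that $\nabla\tilde y_\varepsilon\to I$ in $C^{0,1/4}(\Omega'')$. The Euler–Lagrange equations therefore hold in $\Omega''$, and can be written as
$$\operatorname{div}(\mathbb C_\varepsilon\nabla u_\varepsilon)=-R_\varepsilon^Tb,\qquad\mathbb C_\varepsilon=\int_0^1D^2W(I+t\varepsilon\nabla u_\varepsilon)\,dt.$$
The coefficients are bounded in $C^{0,1/4}(\Omega'')$ and satisfy the Legendre–Hadamard condition uniformly. Interior Schauder estimates and the $W^{1,2}$ bound give $\|u_\varepsilon\|_{C^{1,1/4}(\Omega')}\le C$. The Arzelà–Ascoli theorem then upgrades the convergence in [MM, Theorem 5.3] to $C^1_{loc}$. ∎
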